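# Deterministic Approximate Nearest Neighbor Search with the Optimal Hashing Exponents

Claude

*Autonomous unpublished manuscript*

## Abstract

We give fully deterministic data structures for high-dimensional approximate nearest neighbor search in Hamming space and in $\ell_p$, $1\le p\le2$. For every approximation factor $c>1$, they attain the entire time–space trade-off of optimal randomized data-dependent hashing, up to an arbitrarily small loss in the exponent. In particular, they attain the balanced exponent $1/(2c^p-1)$. One version supports insertions and deletions, and another has near-linear dependence on the dimension $d$ in space and query time.

We also obtain a deterministic $(1+\varepsilon)$-approximation with polynomial preprocessing and $\tilde O(d)$ query time, improving Indyk's factor $3+\varepsilon$ from 2000. Finally, we obtain a deterministic set similarity structure with the Chosen Path exponent. These results answer Ahle's question of whether his Las Vegas data structures have completely deterministic counterparts.

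## 1. Introduction

Let $P$ be a set of $n$ points. A *$c$-approximate nearest neighbor* of a query $q$ is a point of $P$ at distance at most $c\cdot\operatorname{dist}(q,P)$ from $q$. We call a data structure *deterministic* if none of its procedures, including preprocessing, uses randomness.

### Previous results

**Monte Carlo structures.** Locality-sensitive hashing [HIM12] and its data-dependent refinement [AR15] led to the trade-off of Andoni, Laarhoven, Razenshteyn and Waingarten [ALRW17]. Ignoring the dependence on $d$, it gives query time $n^{\rho_q+o(1)}$ and space $n^{1+\rho_u+o(1)}$ in $\ell_p$ whenever

$$c^p\sqrt{\rho_q}+(c^p-1)\sqrt{\rho_u}\ \ge\ \sqrt{2c^p-1}.\tag{1}$$

They proved this optimal in a model that captures hashing and filtering. Outside that model, function inversion can improve the low-space end [McC24]. For Braun-Blanquet set similarity, the Chosen Path algorithm of Christiani and Pagh [CP17] has exponent $\log s_1/\log s_2$.

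**Las Vegas structures.** Following Pagh [Pag16], Ahle [Ahl17] eliminated false negatives, with exponent $1/c$ in Hamming space and exponent $\log s_1/\log s_2$ for sets. Wei [Wei19] did the same for all of (1), with expected query time $\tilde O(dn^{\rho_q+o(1)})$ and space $\tilde O(dn^{1+\rho_u+o(1)})$. These time bounds hold in expectation, for queries independent of the random choices. There are also structures that withstand adaptive queries [KOR00, AHKO26], but their construction is randomized.

**Deterministic structures.** Indyk [Ind00] obtained approximation $3+\varepsilon$ in Hamming space, with polynomial preprocessing, space $n^{O(\varepsilon^{-6})}$ and query time $(d\log n)^{O(1)}$. The survey [AIR18, §3] describes this as the only known polynomial-size deterministic structure with constant approximation. Krauthgamer, Petruschka and Petruschka [KPP26, §3.1] recently built more space-efficient structures on Indyk's reduction. These also lose a constant factor in the approximation.

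For the offline problem, where all queries are given in advance, Alman, Chan and Williams [ACW20] obtained a deterministic $(1+\varepsilon)$-approximation in Hamming space in time roughly $n^{2-\sqrt\varepsilon}$.

To our knowledge, in general dimension no deterministic structure with polynomial preprocessing and query time $d^{O(1)}n^{1-\Omega(1)}$ had been given for any $c<3$. Complete derandomization is the first open problem in [Ahl17].

### New results

Points and queries lie in $\{-U,\dots,U\}^d$, with $n,d,U\ge2$. Hamming space is a special case of $\ell_1$. We work on the real RAM with square roots. The notation $\tilde O$ hides powers of $\log(ndU)$. Constants, including those in exponents, may depend on the parameters declared fixed. All query bounds are worst-case bounds for every query.

**Theorem 1.** Fix $p\in[1,2]$, $c>1$, $\varepsilon>0$, and $\rho_q,\rho_u\ge0$ satisfying (1). There is a deterministic $c$-approximate nearest neighbor structure for at most $n$ points in $\ell_p^d$ with

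- query time $\tilde O(d^{O(1)}n^{\rho_q+\varepsilon})$,
- amortized insertion and deletion time $\tilde O(d^{O(1)}n^{\rho_u+\varepsilon})$,
- space and preprocessing time $\tilde O(d^{O(1)}n^{1+\rho_u+\varepsilon})$.

The factor $d^{O(1)}$ is negligible in the usual regime $d=n^{o(1)}$. For arbitrary $d$, the next theorem matches Wei's Las Vegas space and query bounds up to $n^\varepsilon$.

**Theorem 2.** With the same parameters, there is a deterministic static structure with query time $\tilde O(dn^{\rho_q+\varepsilon})$, space $\tilde O(dn^{1+\rho_u+\varepsilon})$, and preprocessing time $\tilde O(dn^{1+\rho_u+\varepsilon}+d^2n^2)$.

**Theorem 3.** Fix $p\in[1,2]$ and $\varepsilon\in(0,1/2)$. There is a deterministic $(1+\varepsilon)$-approximate nearest neighbor structure in $\ell_p^d$ with query time $\tilde O(d)$. Its space and preprocessing time are $(nd\log U)^{O(\varepsilon^{-4}\log(1/\varepsilon))}$.

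For nonempty $X,Q\subseteq[d]$, let $\operatorname{sim}(X,Q)=|X\cap Q|/\max(|X|,|Q|)$.

**Theorem 4.** Fix $0<s_2<s_1<1$ and $\varepsilon>0$, and let $\rho=\log s_1/\log s_2$. There is a deterministic dynamic structure for at most $n$ subsets of $[d]$ that returns a set of similarity greater than $s_2$ to the query whenever one of similarity at least $s_1$ exists. Its bounds are those of Theorem 1 with $\rho_q=\rho_u=\rho$.

**Corollary 5.** For fixed $p\in[1,2]$, $c>1$ and $\varepsilon>0$, a $c$-approximate closest pair and a $c$-approximate minimum spanning tree in $\ell_p^d$ can be computed deterministically in time $\tilde O(d^{O(1)}n^{1+1/(2c^p-1)+\varepsilon})$.

Since the structures are deterministic, their guarantees also hold against an adaptive adversary who sees the entire memory.

### Ideas

A Las Vegas filter family guarantees that near pairs collide. A deterministic family must also guarantee that no query collides with too many far points, and there are exponentially many queries to check.

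We certify this property using only pairs of data points. In time linear in the number of points, we find either a cluster of smaller radius or a small family of short coordinate blocks. In each block, *every* vector is positively correlated with only a tiny fraction of the centered data. The blocks are short enough that filters can be chosen against all possible restricted queries at once. Recentering dense clusters comes from [AR15, ALRW17], and constructing filters by brute force in short blocks comes from [Ahl17]. Expander walks are also used in [ACW20].

Theorems 2 and 3 need a second idea. Like Indyk [Ind00], we use several projections that preserve distances within $P$ but may distort the query. If the answers from these projections are too far away, they determine a direction in which to move the query. The move subtracts nearly the same amount from its squared distance to every relevant data point, which makes the approximation problem easier. A constant number of moves removes the factor-three loss. Terminal embeddings [CN21] address a related problem using randomness.

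## 2. Two lemmas

On $\mathbb R^m$, write $x\cdot y$ and $\|x\|$ for the usual inner product and norm. Their normalized versions are $\langle x,y\rangle=x\cdot y/m$ and $|x|=\|x\|/\sqrt m$.

Sections 2–4 take place in the cube $\mathcal K=[-1,1]^N$. Here $N$ is a power of four that exceeds a sufficiently large constant, and point sets may contain repetitions. A *block* is a sequence $b\in[N]^k$, and $x_b=(x_{b_1},\dots,x_{b_k})$.

We use explicit constant-degree expanders on $N$ vertices [GG81], whose nontrivial normalized eigenvalues have absolute value at most a constant $\lambda<1$. Healy's Chernoff bound [Hea08] states that for a stationary random walk $a_1,\dots,a_k$ and any functions $f_l:[N]\to[0,1]$,

$$\Pr\Big[\Big|\sum_l\big(f_l(a_l)-\mathbb Ef_l\big)\Big|\ge\beta k\Big]\le2e^{-\beta^2(1-\lambda)k/4}.\tag{2}$$

**Lemma 6 (cluster or sample).** Fix $\epsilon\in(0,1)$ and $A\ge1$, and put $\delta=(\epsilon^2/32)^2$. There is $k$ with $A\ln N\le k=O(\log N)$ for which the following holds. Suppose we are given a nonempty $Y\subseteq\mathcal K$, a center $o\in\mathcal K$, and $R\le1$, with $|x-o|\le R$ on $Y$. In deterministic time $|Y|N^{O(1)}$ we can find one of the following.

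- A *cluster*: a subset $Y'\subseteq Y$ with $|Y'|\ge N^{-O(1)}|Y|$, and a center $o'\in\mathcal K$, such that $|x-o'|^2\le R^2-\delta$ on $Y'$.
- A *sample*: a list of $N^2$ blocks of length $k$ satisfying (S1)–(S3).

**(S1)** For every $f\in[-4,4]^N$, the coordinate averages of $f_b$ and $f$ differ by at most $\epsilon$ for at least $9/10$ of the blocks.

**(S2)** For every block $b$ and every $v\in[-2,2]^k$, at most $N^{-A}|Y|$ points $x\in Y$ have $\langle v,(x-o)_b\rangle>\epsilon$.

**(S3)** For every $v\in[-2,2]^N$, the average of $\langle v,x-o\rangle$ over $x\in Y$ lies in $[-3\epsilon,3\epsilon]$.

*Proof.* Identify $[N]$ with both the field $\mathbb F_N$ and the vertex set of the expander. Fix distinct $z_1,\dots,z_k\in\mathbb F_N$. For a walk $a$ and $i,j\in\mathbb F_N$, define the block

$$b(a,i,j)=(a_l+i+z_lj)_{l=1}^k.$$

There are $N2^{O(k)}=N^{O(1)}$ walks. For a fixed walk and uniform $i,j$, the entries of the block are uniform and pairwise independent. By Chebyshev's inequality, the $N^2$ blocks of *every* walk satisfy (S1), since $16/(k\epsilon^2)\le1/10$ for large $N$.

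Put $\beta=\epsilon^2/32$. Let $\tilde x$ be $x-o$ with each coordinate rounded toward zero to a multiple of $\beta/4$. Rounding changes each product of two coordinates by at most $\beta$. Say that $b$ *flags* the pair $(x,y)$ if $\langle\tilde x_b,\tilde y_b\rangle\ge3\beta$.

If $\langle x-o,y-o\rangle<\beta$, then $\langle\tilde x,\tilde y\rangle<2\beta$. Fix $i,j$, and apply (2) to rescaled translates of the coordinatewise product of $\tilde x$ and $\tilde y$. It follows that a random walk flags such a pair with probability at most $\theta:=2e^{-\gamma k}$, where $\gamma>0$ depends only on $\epsilon$.

For each $x\in Y$, compute

$$\mu(x)=\Pr_{a,i,j,\ y\in Y}\big[b(a,i,j)\text{ flags }(x,y)\big].$$

In a given block, $\tilde x_b$ has only $2^{O(k)}=N^{O(1)}$ possible values. By making a histogram of these values for every block, we compute all the $\mu(x)$ in time $|Y|N^{O(1)}$. The histograms also give the number of pairs flagged by each block.

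*Case 1: some $x$ has $\mu(x)\ge2\theta$.* Then $Y'=\{y\in Y:\langle x-o,y-o\rangle\ge\beta\}$ has at least $\theta|Y|$ points. The point $o'=o+\beta(x-o)$ lies in $\mathcal K$ by convexity. For $y\in Y'$,

$$|y-o'|^2\le R^2-2\beta^2+\beta^2R^2\le R^2-\delta.$$

Thus $Y'$ is a cluster.

*Case 2: every $\mu(x)$ is less than $2\theta$.* Choose a walk whose blocks flag, on average, less than a $2\theta$ fraction of $Y\times Y$. Output its $N^2$ blocks. Each of them flags at most $2\theta N^2|Y|^2$ pairs.

To prove (S2), fix $b$ and $v$, and suppose that $Z=\{x\in Y:\langle v,(x-o)_b\rangle>\epsilon\}$ is nonempty. Since $|v|\le2$,

$$\mathbb E_{x,y\in Z}\langle(x-o)_b,(y-o)_b\rangle=\big|\mathbb E_{x\in Z}(x-o)_b\big|^2>\epsilon^2/4=8\beta.$$

An unflagged pair contributes less than $4\beta$, and any pair contributes at most $4$. So at least a $\beta$ fraction of $Z\times Z$ is flagged, giving

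$$|Z|/|Y|\le N\sqrt{2\theta/\beta}.$$

This is at most $N^{-A}$ when $k$ is a large enough multiple of $\ln N$.

For (S3), use (S1) to choose a block that is accurate for the coordinatewise product of $v$ and $\mathbb E_{x\in Y}(x-o)$. By (S2) applied to $\pm v_b$, the average of $\langle v_b,(x-o)_b\rangle$ has absolute value at most $\epsilon+4N^{-A}\le2\epsilon$. ∎

The second lemma derandomizes filters on a small universe. Let $\mathcal V$ be a finite set of *query types* and $\mathcal U$ a finite set of *data types*. Some pairs in $\mathcal V\times\mathcal U$ are declared *near*, and each data type has a nonnegative weight. A *filter* $F$ accepts some query types and some data types. Its weight $\nu(F)$ is the total weight of the data types it accepts.

**Lemma 7.** Let $0<p_1\le p_q,p_u\le1$ and $p_2>0$. Suppose an explicitly given distribution on a finite set $\Omega$ of filters has these properties.

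- Each near pair is jointly accepted with probability at least $p_1$.
- Each query type is accepted with probability at most $p_q$, and each data type with probability at most $p_u$.
- $\mathbb E[\nu(F)\mathbf 1\{F\text{ accepts }v\}]\le p_2$ for every $v\in\mathcal V$.

Put $\Lambda=\log(2+|\mathcal U|+|\mathcal V|)$. In deterministic time polynomial in $|\Omega|,|\mathcal U|,|\mathcal V|$ and $1/p_1$, we can find a list of $O(\Lambda/p_1)$ filters such that:

- every near pair is jointly accepted by some filter;
- each data type is accepted by $O(\Lambda p_u/p_1)$ filters;
- each query type is accepted by $O(\Lambda p_q/p_1)$ filters, of total weight $O(\Lambda p_2/p_1)$.

*Proof.* Replace every filter of weight greater than $2p_2/p_1$ by one that accepts nothing. By Markov's inequality, a given query type was accepted by such a filter with probability at most $p_1/2$. Each near pair is therefore still jointly accepted with probability at least $p_1/2$.

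Consider the following $[0,1]$-valued functions $f$ of a filter: the acceptance indicator of each type and, for each query type $v$, the function

$$\frac{p_1}{2p_2}\,\nu(F)\,\mathbf 1\{F\text{ accepts }v\}.$$

Let $m$ be one more than the total number of these functions and near pairs, and let $L=\lceil(2/p_1)\ln(4m)\rceil$. After choosing $F_1,\dots,F_l$, define

$$\Phi_l=\#\{\text{uncovered near pairs}\}\,(1-p_1/2)^{L-l}+\frac1{4m}\sum_f\prod_{i\le l}\frac{1+f(F_i)}{1+\mathbb Ef}.$$

We have $\Phi_0\le1/2$, and a random next filter does not increase $\Phi$ in expectation. By trying all filters at each step, we obtain $\Phi_L\le1/2$.

No near pair then remains uncovered. Also, $2^t\le1+t$ on $[0,1]$, so every $f$ satisfies $2^{\sum_if(F_i)}\le4m\,e^{L\mathbb Ef}$. Hence $\sum_if(F_i)=O(\Lambda+L\,\mathbb Ef)$, which gives all the stated bounds. ∎

## 3. Routers

We treat two problems in $\mathcal K$ together. Each has a cost $D(q,x)\ge0$, thresholds $D_1<D_2$, and exponents $\rho_q,\rho_u$.

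**The distance problem.** Fix $r\in(0,1]$ and $c>1$. Let $D(q,x)=|q-x|^2$, $D_1=r^2$ and $D_2=c^2r^2$. Put $\alpha=1-1/c^2$. The exponents are any nonnegative pair with

$$\sqrt{\rho_q}+\alpha\sqrt{\rho_u}=\sqrt{1-\alpha^2}.\tag{3}$$

This is equality in (1) for $p=2$.

**The overlap problem.** Fix $\kappa\in(0,1)$ and $0<s_2<s_1<1$. Points and queries belong to $\{0,1\}^N$ and have at most $\kappa N$ ones. Let $D(q,x)=1-\langle q,x\rangle$, $D_i=1-\kappa s_i$, and $\rho_q=\rho_u=\log s_1/\log s_2$. All constants below are uniform for $\kappa$ in a compact subset of $(0,1)$.

Call $x$ *near* $q$ if $D(q,x)\le D_1$. Call $q$ *remote from* $Y$ if $\mathbb E_{x\in Y}D(q,x)>D_2$.

A *$(T,\eta)$-router* for $Y$ consists of $N^{O(1)}$ subsets of $Y$, called *buckets*, and a map from queries $q$ to lists $\mathcal B(q)$ of buckets. The map has description size and evaluation time $N^{O(1)}$. We require:

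**(R1)** Each point lies in at most $T^{\rho_u+\eta}$ buckets.

**(R2)** Each list $\mathcal B(q)$ has at most $T^{\rho_q+\eta}$ buckets, of total size at most $T^{\rho_q-1+\eta}|Y|$.

**(R3)** If $q$ is remote from $Y$, then every point of $Y$ near $q$ lies in a bucket of $\mathcal B(q)$.

**Proposition 8.** For either problem and every fixed $\eta>0$, there are a constant $\delta>0$ and $T=N^{\Theta(1)}$ with the following property. Suppose $o\in\mathcal K$, $R\le1$, and $R^2-\delta<|x-o|^2\le R^2$ on a nonempty set $Y$. In deterministic time $|Y|N^{O(1)}$, we can find a cluster as in Lemma 6 or a $(T,\eta)$-router for $Y$.

*Proof.* Choose a small constant $\epsilon$, set $T=N^{1/\epsilon}$, and then choose a large constant $A$. In this proof, the constants in $O(\epsilon)$ depend only on the problem's parameters. Apply Lemma 6, and suppose it returns a sample.

In each block we will assign types to points and queries, from a set of size $2^{O(k)}=N^{O(1)}$. Some types are *admissible*. A point or query with an inadmissible type ignores that block. The weight of a data type is the fraction of $Y$ having that type.

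We apply Lemma 7 to the admissible types of each block. Each selected filter defines a bucket, consisting of the points whose types it accepts. The list $\mathcal B(q)$ contains the buckets, over all blocks, whose filters accept the type of $q$.

The overhead $O(N^2\Lambda)$ is at most $T^{3\epsilon}$. It therefore suffices to prove two things.

(i) If $q$ is remote from $Y$ and $x\in Y$ is near $q$, their types are admissible and near in some block.

(ii) Each block has a filter distribution with support size $N^{O(1)}$, with $p_1\ge N^{-O(1)}$, and with

$$\frac{p_u}{p_1}\le T^{\rho_u+O(\epsilon)},\qquad\frac{p_q}{p_1}\le T^{\rho_q+O(\epsilon)},\qquad\frac{p_2}{p_1}\le T^{\rho_q-1+O(\epsilon)}.\tag{4}$$

**Distance problem, part (i).** Let $q$ be remote and let $x\in Y$ be near $q$. Put $a=|x-o|\le1$ and $a'=|q-o|\le2$. By (S3) and $\delta\le\epsilon$,

$$c^2r^2<\mathbb E_{y\in Y}|q-y|^2\le a'^2+R^2+6\epsilon\le a^2+a'^2+7\epsilon.$$

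For small $\epsilon$, it follows that

$$2aa'\ge2\langle q-o,x-o\rangle\ge a^2+a'^2-r^2\ge(c^2-1)r^2/2.$$

Thus $a,a'\ge a_0:=(c^2-1)r^2/8$. The cosine of the angle between $q-o$ and $x-o$ is at least

$$\frac{a^2+a'^2-r^2}{a^2+a'^2}\ge1-\frac{r^2}{c^2r^2-7\epsilon}=\alpha-O(\epsilon).$$

The type of a point or query $z$ in block $b$ is $(z-o)_b$, rounded toward zero to multiples of $\epsilon$. A type $u$ is admissible if $|u|\ge a_0/2$.

By (S1), some block preserves the two squared norms and the inner product of $q-o$ and $x-o$ to within $\epsilon$. Rounding adds an error of at most $4\epsilon$. In that block both types are admissible, and their angle is at most $\phi+C_1\epsilon$. Here $\phi=\arccos\alpha<\pi/2$, and $C_1$ depends only on $c$ and $r$. Declare admissible types near if they satisfy this angle bound. This proves (i).

**Distance problem, part (ii).** We use a sign-vector version of the spherical filters of [BDGL16, ALRW17]. Set $\phi_u=\arctan\sqrt{\rho_u}$ and $\phi_q=\phi-\phi_u$. By (3), both angles lie in $[0,\phi]$, and

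$$\rho_u=\frac{\sin^2\phi_u}{\cos^2\phi_u},\qquad\rho_q=\frac{\sin^2\phi_q}{\cos^2\phi_u}.\tag{5}$$

Let $t_u=t\cos\phi_u$ and $t_q=t\cos\phi_q$, where $t>0$ is determined by $e^{t_u^2/2}=T$. Since $\cos\phi_u\ge\alpha$, we have $t^2=\Theta(\ln T)$. Write $\hat u=u/\|u\|$.

A filter is a uniform $s\in\{\pm1\}^k$. It accepts a data type $u$ if $s\cdot\hat u\ge t_u$, and a query type $v$ if $s\cdot\hat v\ge t_q$. By Hoeffding's inequality we may take $p_u=1/T$ and $p_q=e^{-t_q^2/2}$.

To bound $p_2$, fix an admissible $v$. By (S2), the admissible data types outside a set of weight $N^{-A}$ satisfy $\langle v,u\rangle\le3\epsilon$, and hence $\hat v\cdot\hat u\le12\epsilon/a_0^2$. Joint acceptance implies

$$s\cdot(t_q\hat v+t_u\hat u)\ge t_q^2+t_u^2.$$

For these types, the vector in parentheses has squared norm at most $(1+O(\epsilon))(t_q^2+t_u^2)$. Apply Hoeffding's inequality again, and choose $A$ so that $N^{-A}\le e^{-t^2}$. We may then take $p_2=p_qp_uT^{O(\epsilon)}$.

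To bound $p_1$, let $v,u$ be near. On the short arc from $\hat v$ to $\hat u$, choose a unit vector $m$ at angle at most $\phi_q$ from $\hat v$ and at most $\phi_u+C_1\epsilon$ from $\hat u$. Since $\hat v\cdot\hat u\ge0$, the vector $m$ is a combination of $\hat v$ and $\hat u$ with coefficients in $[0,1]$. Admissibility then gives $\|m\|_\infty\le8/(a_0\sqrt k)$.

For a suitable constant $C_2$, the vector $\mu=(1+C_2\epsilon)tm$ satisfies

$$\mu\cdot\hat v\ge t_q+\epsilon t,\qquad\mu\cdot\hat u\ge t_u+\epsilon t.$$

Because $k\ge A\ln N$, taking $A$ large also ensures $\|\mu\|_\infty\le\epsilon$.

Let $\mathbb Q$ be the product distribution on $\{\pm1\}^k$ with mean $\mu$, and let $E$ be the event of joint acceptance. Under $\mathbb Q$, both $s\cdot\hat v$ and $s\cdot\hat u$ have variance at most $1$. So $\mathbb Q(E)\ge1-2/(\epsilon t)^2\ge1-\epsilon$ for large $N$. The relative entropy of $\mathbb Q$ with respect to the uniform distribution $\mathbb P$ is

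$$\mathrm{KL}(\mathbb Q\,\|\,\mathbb P)=\sum_i\big(\mu_i^2/2+O(\mu_i^4)\big)\le(1+O(\epsilon))t^2/2.$$

The data-processing inequality gives $\mathbb Q(E)\ln(1/\mathbb P(E))\le\mathrm{KL}(\mathbb Q\,\|\,\mathbb P)+\ln2$. We may therefore take $p_1=e^{-t^2/2}T^{-O(\epsilon)}$. Together with (5), these estimates give (4).

**Overlap problem.** The type of $z$ is $z_b\in\{0,1\}^k$. Make the following definitions.

- A data type $u$ is admissible if $|u|^2\le\kappa+\epsilon$.
- A query type $v$ is admissible if $|v|^2\le\kappa+\epsilon$ and $\langle v,o_b\rangle\le\kappa s_2+4\epsilon$.
- Admissible types are near if $\langle v,u\rangle\ge\kappa s_1-\epsilon$.

If $q$ is remote, (S3) gives $\langle q,o\rangle\le\kappa s_2+3\epsilon$. By (S1), some block is accurate for all four of $|x|^2$, $|q|^2$, $\langle q,x\rangle$ and $\langle q,o\rangle$. This proves (i).

For (ii), we use the filters of [CP17]. Choose $t=\lceil\ln T/\ln(1/s_2)\rceil$ independent uniform positions in $[k]$, and accept a type if it has ones in all of them. The filter depends only on the set of positions, so there are at most $2^k$ filters. Their probabilities are computed by counting surjections.

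The joint acceptance probability of $v,u$ is $\langle v,u\rangle^t$. Using (S2) for $p_2$, we may take

$$p_1=(\kappa s_1-\epsilon)^t,\qquad p_q=p_u=(\kappa+\epsilon)^t,\qquad p_2=(\kappa s_2+5\epsilon)^t+N^{-A}.$$

Choose $A$ with $N^{-A}\le(\kappa s_2)^t$. Since $s_2^t=\Theta(T^{-1})$ and $s_1^t=\Theta(T^{-\rho_q})$, we obtain (4). ∎

## 4. The dynamic search tree

In this section, $M$ denotes a factor $(N\log n)^{O(1)}$ that may change between occurrences.

**Proposition 9.** For either problem and fixed $\eta\in(0,1/2)$, there is a deterministic dynamic structure for at most $n$ points with the following guarantee. If some stored point is near $q$, it returns a stored point $x$ with $D(q,x)\le D_2/(1-\eta)$. Query time is $Mn^{\rho_q+2\eta}$, and amortized update time is $Mn^{\rho_u+\eta}$. Space and preprocessing time are $Mn^{1+\rho_u+\eta}$.

*Proof.* Take $T$ and $\delta$ from Proposition 8, and let $L=\lceil\log_Tn\rceil$, so that $n\le T^L\le nT$. We first support deletions only.

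**Construction.** A node has a set of points, a ball $(o,R)$ containing them, and a level. The root has ball $(0,1)$ and level $0$. A node of level $L$ is a leaf and stores a list of its points.

At any other node, the points with $|x-o|^2\le R^2-\delta$, if there are any, form a *cluster child* with ball $(o,\sqrt{R^2-\delta})$. The remaining points form the *residual set* $Y$.

We then *refresh* the node by applying Proposition 8 repeatedly to $Y$. Each cluster found is removed from $Y$ and becomes a cluster child with ball $(o',\sqrt{R^2-\delta})$. We stop when $Y$ is empty or a router is found. Each nonempty bucket of the router becomes a *bucket child* with ball $(o,R)$. Cluster children have the level of their parent, and bucket children have the next level. All children are built recursively.

Every root-to-node path has at most $1/\delta$ cluster edges, because each one decreases $R^2$ by $\delta$. A node acquires at most $N^{O(1)}\log n$ cluster children over its lifetime. Indeed, its residual set never grows, and each cluster from Proposition 8 removes an $N^{-O(1)}$ fraction of that set.

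Store $Y$ at the leaves of a balanced binary tree that records the count, $\sum x$ and $\sum|x|^2$ for each subtree. These determine the average of $D(q,\cdot)$ over that subtree. By always descending to the side with smaller average, we find in time $O(N\log n)$ a point whose cost is at most the average over $Y$.

**Deletions.** Each node records which children contain each of its points. A deletion follows these records and removes all copies of the point. Empty nodes are discarded.

Let $Y_0$ be a node's residual set at the end of its last refresh. Once at least $\eta|Y_0|$ of these points have been deleted, discard the node's bucket children and refresh it, keeping its cluster children. Thus $|Y|\ge(1-\eta)|Y_0|$ between operations.

**Queries.** At a leaf, scan the list for a point of cost at most $D_2/(1-\eta)$. At any other node with nonempty $Y$, find a point of $Y$ of at most average cost. If its cost is at most $D_2/(1-\eta)$, return it and stop. Otherwise, visit the bucket children in $\mathcal B(q)$. Unless the query has stopped, also visit all cluster children.

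If we proceed to the buckets, the average cost over $Y$ exceeds $D_2/(1-\eta)$. Since costs are nonnegative, $q$ is then remote from $Y_0$. By (R3), a near point at this node lies in a visited bucket child or in a cluster child. So the query either stops with a valid answer or reaches a leaf containing the near point.

**Query time.** A path has at most $L$ bucket edges and $1/\delta$ cluster edges. There are $(L+2)^{O(1)}$ possible patterns of edge kinds. At each cluster edge the query has at most $M$ choices, and at each bucket edge at most $T^{\rho_q+\eta}$. It therefore visits at most $MT^{(\rho_q+\eta)L}\le Mn^{\rho_q+\eta}$ nodes.

It remains to count the points scanned in leaves. Let $m_0\le n$ be the size of the root. For $l\ge1$, let $m_l$ be the total size of the visited bucket children of level $l$. The residual sets reachable from a node by cluster edges are disjoint subsets of that node's points. Hence (R2) and $|Y_0|\le2|Y|$ give

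$$m_{l+1}\le2T^{\rho_q-1+\eta}m_l.$$

Since $n\le T^L$ and $2\le T^\eta$, we get $m_L\le T^{(\rho_q+2\eta)L}\le Mn^{\rho_q+2\eta}$.

**Space and update time.** Put $W=T^{\rho_u+\eta}$. Within a level, a copy of a point follows at most $1/\delta$ cluster edges to one residual set. By (R1), it then creates at most $W$ copies at the next level. The work at a node is at most $M$ per point. Building or refreshing a subtree at level $l$ thus costs at most $MW^{L-l}$ per point involved. Taking $l=0$ gives the preprocessing bound, and the same count of copies gives the space bound.

Charge a refresh to the at least $\eta|Y_0|$ deletions that caused it. A deleted point lies in at most $W^l$ residual sets of level $l$, and each charges it at most $MW^{L-l}$. Summing over levels gives amortized deletion time $MW^L\le Mn^{\rho_u+\eta}$.

For insertions, use the logarithmic method [BS80]. Keep $O(\log n)$ trees, merge them as in a binary counter, and rebuild everything after every $n$ updates. A query searches all the trees. This costs only logarithmic factors. ∎

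## 5. Embeddings and applications

We need to map Euclidean space into $\mathcal K$ while keeping the search radius bounded below by a constant.

**Lemma 10.** Fix $c\ge1$ and $\xi\in(0,1)$. There is a constant $r\in(0,1]$ such that, for all $d$ and $\Delta\ge2$, there is a map $\varphi$ from the radius-$\Delta$ ball about the origin of $\mathbb R^d$ into $[-1,1]^N$ with

$$(1-\xi)r^2\min(\|x-y\|^2,c^2)\le|\varphi(x)-\varphi(y)|^2\le r^2\|x-y\|^2.$$

Both $N$ and the deterministic time to evaluate $\varphi$ are $(d\log\Delta)^{O(1)}$.

*Proof.* Let $\gamma\le\xi/2$ be a negative power of two. Assign a sign vector $\chi(m)$ to each integer $m$ of magnitude at most $\Delta\sqrt d+2$, so that distinct integers receive vectors differing in at least a quarter of their positions. A Reed–Solomon code concatenated with a Hadamard code does this, with length a power of two and $O(\log^2(d\Delta))$.

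Choose a uniform code position $i$ and a uniform shift $\theta\in(\gamma/4)\mathbb Z\cap[0,2)$. For real $a$ of magnitude at most $\Delta\sqrt d$, define

$$\psi_{i,\theta}(a)=\chi\big(\lfloor(a+\theta)/2\rfloor\big)_i\cdot\operatorname{dist}(a+\theta,2\mathbb Z).$$

This function is continuous, takes values in $[-1,1]$, and is piecewise linear with slopes $\pm1$. Its slope changes only where $a+\theta$ is an integer. With $\gamma'=\gamma^3/512$, we claim that

$$\mathbb E\big(\psi(a)-\psi(a')\big)^2\ge(1-\gamma)\min\big((a-a')^2,\gamma'\big).\tag{6}$$

If $0\le a'-a\le\gamma$, an integer lies strictly between $a+\theta$ and $a'+\theta$ with probability at most $\gamma$. This gives (6).

If $a'-a>\gamma$, then with probability at least $\gamma/8$, the number $a+\theta$ lies between $\gamma/4$ and $\gamma/2$ below an even integer. In that event, $a$ and $a'$ use different codewords. Their signs differ with probability at least $1/4$, and then their images differ by at least $\gamma/4$. The expectation is thus at least $\gamma'$, proving (6).

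Let $g$ range over an explicit four-wise independent family of $d^{O(1)}$ vectors in $\{\pm1\}^d$, whose size is a power of two. The coordinates of $\varphi(x)$ are all the numbers $\psi_{i,\theta}(r\,g\cdot x)$. Repeat all coordinates equally often to make $N$ a sufficiently large power of four.

The upper bound holds because $\psi$ is $1$-Lipschitz and $\mathbb E(g\cdot z)^2=\|z\|^2$. For the lower bound, shrink $x-y$ to a vector $z$ of norm $\min(\|x-y\|,c)$, and put $Z=r\,g\cdot z$. By (6), the squared distance of the images is at least $(1-\gamma)\mathbb E\min(Z^2,\gamma')$. Four-wise independence gives

$$\mathbb E\min(Z^2,\gamma')\ge\mathbb EZ^2-\mathbb EZ^4/\gamma'\ge r^2\|z\|^2\,(1-3r^2c^2/\gamma').$$

Choose $r$ with $3r^2c^2\le\gamma\gamma'$, and use $(1-\gamma)^2\ge1-\xi$. ∎

**Proposition 11.** For $p=2$, Theorem 1 holds for real data points in a known ball of radius $\Delta\ge2$ with pairwise distances at least $1/2$, and for arbitrary real queries. Here $\Delta$ replaces $U$ in the bounds.

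*Proof.* Choose $1<c_0<c_1<c$ so close to $c$ that $(\rho_q+\varepsilon/2,\rho_u+\varepsilon/2)$ satisfies (1) for $c_0$. Scale this pair down until equality holds. Choose $\sigma>0$ with $(1+\sigma)c_1\le c$.

We use the standard reduction to fixed radii. Take a geometric sequence of radii $a$, of ratio $1+\sigma$, from $1/(4c)$ to at least $2\Delta/\sigma$. For each $a$, we will build a structure that returns a point within $c_1a$ whenever there is one within $a$. We return the closest among their answers and one arbitrary stored point.

This is a $c$-approximation. If $\operatorname{dist}(q,P)\le1/(4c)$, the first structure returns the exact nearest neighbor, by the separation assumption. If $\operatorname{dist}(q,P)\ge2\Delta/\sigma$, any point is a $(1+\sigma)$-approximation. Otherwise, the first radius that is at least $\operatorname{dist}(q,P)$ gives a valid answer. In particular, only queries in a ball of radius $O(\Delta)$ need to be searched.

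For a given radius, center the ball at the origin and rescale so that $a=1$. Choose $\xi>0$ and $\eta\le\varepsilon/4$ small enough that

$$c_0^2/(1-\eta)<(1-\xi)c_1^2.$$

Apply Lemma 10 with $c_1$ and $\xi$, and then Proposition 9 to the distance problem with parameters $r,c_0$. A point within distance $1$ of $q$ becomes a near point. The answer $x$ then satisfies $|\varphi(q)-\varphi(x)|^2<(1-\xi)r^2c_1^2$, which forces $\|q-x\|<c_1$. ∎

The next lemma discretizes the classical helix embedding of von Neumann and Schoenberg.

**Lemma 12.** Fix $p\in[1,2)$ and $\xi\in(0,1)$. There are $S>0$ and a map $\Psi$ on $\{-U,\dots,U\}^d$ such that

$$\|\Psi(x)-\Psi(y)\|^2=(1\pm\xi)S\|x-y\|_p^p.$$

The images have $O(d\log U)$ integer coordinates of magnitude $U^{O(1)}$, and are computable deterministically in time $\tilde O(d)$.

*Proof.* It suffices to embed one coordinate and concatenate the images. Let $g(t)=(2-2\cos t)/t^p$. Since $g(t)\le\min(t^{2-p},4t^{-p})$, the integral $I=\int_0^\infty g(t)\,dt/t$ is finite and positive.

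Choose a large constant $B$, and then $\lambda>1$ close to $1$. Uniformly in $t>0$,

$$(\ln\lambda)\sum_jg(\lambda^jt)=(1\pm\xi/3)I$$

whenever the sum includes all integers $j$ with $\lambda^jt\in[1/B,B]$. Indeed, those terms form a Riemann sum on a compact interval, and the other terms are bounded by two small geometric tails.

Map an integer $a$ to the pairs $\lambda^{-jp/2}(\cos\lambda^ja,\ \sin\lambda^ja)$, for the $O(\log U)$ indices with $1/(2UB)\le\lambda^j\le B$. If two integers differ by $t\in[1,2U]$, their images have squared distance

$$t^p\sum_jg(\lambda^jt)=(1\pm\xi/3)\,t^pI/\ln\lambda.$$

Finally, multiply by a sufficiently large multiple of $\log U$, and approximate each coordinate by an integer to within $1$. Since $t\ge1$, the extra relative error is at most $\xi/3$. ∎

**Proof of Theorem 1.** For $p=2$, use Proposition 11. For $p<2$, Lemma 12 reduces the problem to Euclidean search with an approximation factor arbitrarily close to $c^{p/2}$. As in Proposition 11, this small loss is absorbed by increasing both exponents by $\varepsilon/2$. ∎

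**Proof of Theorem 4.** For each $w\in[d]$, keep a structure containing the sets of size at most $w$. For a query $Q$, search all structures with $w\ge|Q|$ and check their answers.

If $\operatorname{sim}(X,Q)\ge s_1$, then $|X\cap Q|\ge s_1w$ for $w=\max(|X|,|Q|)$. In that structure, any $X'$ with $|X'\cap Q|>s_2w$ is a valid answer.

Fix $w$ and a small constant $\xi$. Choose a power of two $m$ with $\kappa:=w/m\in(\xi/2,\xi]$. Take an explicit pairwise independent family of $d^{O(1)}$ functions $h:[d]\to[m]$, whose size is a power of two. Let $\varphi(X)$ concatenate the indicator vectors of all the sets $h(X)$. Repeat coordinates to make its length $N=d^{O(1)}$ a large power of four.

Then $\varphi(X)$ has at most $\kappa N$ ones. Counting colliding pairs shows that $\mathbb E_h|h(X)\cap h(Q)|=|X\cap Q|\pm w^2/m$. Hence

$$\langle\varphi(X),\varphi(Q)\rangle=\kappa\big(|X\cap Q|/w\pm\xi\big).$$

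Apply Proposition 9 to the overlap problem with similarities $s_1-\xi$ and $s_2+2\xi$, taking $\eta=\xi^2/4$. A set with $|X\cap Q|\ge s_1w$ becomes a near point. The answer $X'$ has inner product at least $\kappa(s_2+2\xi)-2\eta>\kappa(s_2+\xi)$, so $|X'\cap Q|>s_2w$. The exponents tend to $\rho$ as $\xi\to0$. ∎

**Proof of Corollary 5.** Handle duplicate points by sorting. For closest pair, query each point before inserting it, using Theorem 1 with $\rho_q=\rho_u$.

For the spanning tree we follow [HIM12]. Take $c'<c$ close to $c$, and a geometric sequence of radii $a$ with ratio $c/c'$ that covers all pairwise distances. For each $a$, perform a graph search, keeping the unvisited points in a $c'$-approximate structure. From each visited point, query repeatedly. While the answer is within $c'a$, connect it to that point and move it to the visited set. Start a new component when the current one is exhausted.

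This takes $O(n)$ operations per radius. It yields a forest with edges of length at most $c'a$, in which all pairs at distance at most $a$ are connected. In the union of these forests, two points at distance $t$ are therefore joined by a path whose edges have length at most $ct$.

The weight of a minimum spanning tree is $\int_0^\infty(\operatorname{comp}(t)-1)\,dt$, where $\operatorname{comp}(t)$ counts the components formed by edges of length at most $t$. So a minimum spanning tree of the union is a $c$-approximation. ∎

## 6. Deterministic dimension reduction for all queries

We use the derandomized Johnson–Lindenstrauss lemma of Engebretsen, Indyk and O'Donnell [EIO02]. Given $m\ge d$ vectors in $\mathbb R^d$ and $\xi\in(0,1/2)$, it finds a matrix with $O(\xi^{-2}\log m)$ rows that preserves all their squared norms within a factor $1\pm\xi$. It runs in deterministic time $md(\xi^{-1}\log m)^{O(1)}$.

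By padding with zeros, assume that $d$ is a power of two.

**Theorem 13.** Fix $c\ge1$ and $\delta\in(0,1)$. Given a set $P\subset\mathbb R^d$ of $n$ points, we can compute in deterministic time $\tilde O(d^2n^2)$ linear maps $\Pi_1,\dots,\Pi_d:\mathbb R^d\to\mathbb R^k$, with $k=O(\delta^{-4}\log(nd))$, such that:

- each map preserves the distances in $P$ within a factor of two;
- for every $q\in\mathbb R^d$, a $(1+\delta)c$-approximate nearest neighbor can be found using $O(\delta^{-3})$ $c$-approximate nearest neighbor queries to each set $\Pi_jP$, and $\tilde O(d)$ additional time.

The reduction uses $\tilde O(dn)$ space. The constants in the bounds on $k$ and on the number of queries depend only on an upper bound for $c$.

*Proof.* **The maps.** We will choose $\xi=\Theta(\delta^2)$ below. Let $D_j$ be the diagonal matrix whose diagonal is row $j$ of the $d\times d$ Walsh–Hadamard sign matrix. Apply [EIO02] to the standard basis vectors $e_i$ and to all vectors $D_j(x-x')$ with $x,x'\in P$. Call the resulting matrix $A$, and set $\Pi_j=AD_j$. Then

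$$\|\Pi_j(x-x')\|^2=(1\pm\xi)\|x-x'\|^2\qquad(x,x'\in P,\ j\in[d]).\tag{7}$$

The columns of the Hadamard matrix are orthogonal. So, for uniform $j$ and *every* $y\in\mathbb R^d$,

$$\mathbb E_j\|\Pi_jy\|^2=\sum_iy_i^2\|Ae_i\|^2=(1\pm\xi)\|y\|^2.\tag{8}$$

Using $k$ fast Hadamard transforms, we can compute all the vectors $\Pi_jy$ in time $O(kd\log d)$. The same holds for any sum $\sum_j\Pi_j^{\mathsf T}y_j$. We store $A$, $P$ and all the projected points.

**One round.** We maintain a point $z$, initially $q$. Write $\varrho=\operatorname{dist}(z,P)$; this quantity is used only in the analysis. Query each set $\Pi_jP$ with $\Pi_jz$, and let $x_j\in P$ be the point returned.

By Carathéodory's theorem, the average of the $d$ vectors $(\Pi_1x_j,\|\Pi_1x_j\|^2)\in\mathbb R^{k+1}$ is a convex combination of at most $k+2$ of them. Repeated Gaussian elimination finds such weights $\lambda_j$ in time $dk^{O(1)}$. Define

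$$G(y)=\mathbb E_j\|\Pi_j(y-x_j)\|^2,\qquad H(y)=\sum_j\lambda_j\|y-x_j\|^2.$$

For every $x$, the choice of weights gives $\sum_j\lambda_j\|\Pi_1(x-x_j)\|^2=\mathbb E_j\|\Pi_1(x-x_j)\|^2$. Three applications of (7) now show that

$$H(x)=(1\pm O(\xi))\,G(x)\qquad\text{for every }x\in P.\tag{9}$$

The guarantee of the low-dimensional queries, together with (8), gives

$$G(z)\le(1+\xi)c^2\varrho^2.\tag{10}$$

Compute $H(z)$, $G(z)$, their difference $\Gamma=H(z)-G(z)$, and the vector

$$w=\tfrac12\nabla(H-G)(z)=\sum_j\lambda_j(z-x_j)-\mathbb E_j\Pi_j^{\mathsf T}\Pi_j(z-x_j).$$

This takes time $\tilde O(d)$. We claim that, for a constant $C\ge2$ depending only on an upper bound for $c$,

$$\varrho^2\le H(z)\le C\varrho^2,\qquad\|w\|^2\le C\varrho^2,\tag{11}$$

$$\big|\Gamma+2w\cdot(x-z)\big|\le C\xi\|x-z\|^2\qquad\text{for every }x\in P.\tag{12}$$

To see this, use the triangle inequality, (8) and (10). For $x\in P$ they give

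$$\sqrt{G(x)}\le\sqrt{G(z)}+\sqrt{1+\xi}\,\|x-z\|=O(\|x-z\|).$$

If $x^*$ is nearest to $z$, then (9) gives $\sqrt{H(z)}\le\sqrt{H(x^*)}+\varrho=O(\varrho)$. Also $H(z)\ge\varrho^2$, since every $x_j$ lies in $P$. By Cauchy–Schwarz and (8),

$$\|w\|\le\sqrt{H(z)}+\sqrt{(1+\xi)G(z)}=O(\varrho).$$

This proves (11). For (12), expand the two quadratics about $z$:

$$H(x)-G(x)=\Gamma+2w\cdot(x-z)+\Big(\|x-z\|^2-\mathbb E_j\|\Pi_j(x-z)\|^2\Big).$$

The left side is $O(\xi)\|x-z\|^2$ in absolute value, by (9) and the bound on $G(x)$. So is the last term, by (8).

**The algorithm.** Set

$$\tau=\frac{\delta}{4C},\qquad\beta=\frac{\delta^2}{16C},\qquad\xi=\frac\beta2,\qquad\zeta=C\tau\xi=\frac{\beta\delta}8,\qquad J=\Big\lceil\frac{\ln C}{2\zeta}\Big\rceil.$$

If $H(z)\le(1+\delta)G(z)$, or if $J$ moves have already been made, stop. Return the point closest to $z$ among the $x_j$ with $\lambda_j>0$. Otherwise, move to $z'=z-\tau w$ and start another round. There are $O(\delta^{-3})$ rounds.

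**The effect of a move.** When a move is made, $\Gamma>\frac\delta{1+\delta}H(z)\ge\delta\varrho^2/2$. By (12), every $x\in P$ satisfies

$$\|x-z'\|^2=\|x-z\|^2+2\tau w\cdot(x-z)+\tau^2\|w\|^2=(1\pm\zeta)\|x-z\|^2-b,\tag{13}$$

where $b=\tau\Gamma-\tau^2\|w\|^2$ does not depend on $x$. By (11),

$$b\ge\tau(\delta/2-\tau C)\varrho^2=\beta\varrho^2.$$

Call $x$ *$K$-good for $z$* if $\|x-z\|^2\le K\operatorname{dist}(z,P)^2$. Suppose that $x$ is $K$-good for $z'$, with $K\ge1+\delta$. Applying (13) to $x^*$ gives $\operatorname{dist}(z',P)^2\le(1+\zeta)\varrho^2-b$. Apply (13) also to $x$, and use $K-1\ge K\delta/2$:

$$\begin{aligned}(1-\zeta)\|x-z\|^2&\le K(1+\zeta)\varrho^2-(K-1)b\\&\le K(1+\zeta-\beta\delta/2)\varrho^2=K(1-3\zeta)\varrho^2.\end{aligned}$$

Thus $x$ is $(1-2\zeta)K$-good for $z$. In general, undoing a move turns a guarantee $K$ into the guarantee $(1-2\zeta)\max(K,1+\delta)$.

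**Correctness.** The returned point has squared distance at most $H(z)$ from the final point $z$.

If we stopped because $H(z)\le(1+\delta)G(z)$, then by (10) the answer is $(1+\delta)(1+\xi)c^2$-good for $z$. Undoing the moves preserves this guarantee.

If we stopped after $J$ moves, then by (11) the answer is $C$-good for $z$. Since $C(1-2\zeta)^J\le1$, undoing the moves shows that it is $(1+\delta)$-good for $q$.

In both cases it is a $(1+\delta)c$-approximate nearest neighbor of $q$. ∎

**Proof of Theorem 2.** By Lemma 12, it suffices to treat $p=2$. Apply Theorem 13 with a factor $c'<c$ close to $c$, and with $(1+\delta)c'\le c$. Each set $\Pi_jP$ has dimension $O(\log(nd))$, minimum distance at least $1/2$, and diameter $O(U\sqrt d)$.

Build the structure of Proposition 11 on each of these $d$ sets. Its polynomial dependence on the dimension is now polylogarithmic in $nd$. The change from $c$ to $c'$ is absorbed in $\varepsilon$. ∎

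**Proof of Theorem 3.** Again reduce to $p=2$ by Lemma 12. Apply Theorem 13 with $\delta$ and $c-1$ equal to small multiples of $\varepsilon$. For each projected set, use the reduction to fixed radii from Proposition 11, with $\sigma=\Theta(\varepsilon)$ sufficiently small.

At radius $a$, use the grid table of [HIM12]. Partition $\mathbb R^k$ into cubes of side $\sigma a/\sqrt k$. Store, in sorted order, each cube that meets a radius-$a$ ball about a data point, together with one such point. A volume estimate gives $O(1/\sigma)^k$ cubes per point, and they can be enumerated by graph search. If a point lies within $a$ of the query, looking up the query's cube returns a point within $(1+\sigma)a$, in polylogarithmic time.

Since $k=O(\varepsilon^{-4}\log(nd\log U))$, the stated bounds follow. ∎

## 7. Limitations

The exponents hidden in $d^{O(1)}$ and $\tilde O$ grow quickly as $\varepsilon\to0$, so the results are asymptotic. The update bounds are amortized.

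When $d$ is polynomial in $n$, we obtain the space and query bounds of the Las Vegas structures, but not always their preprocessing time. The term $d^2n^2$ in Theorem 2 comes only from constructing the Johnson–Lindenstrauss matrix. Whether this term can be removed deterministically remains open.
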